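\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem~\ref{thm:main}}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\title[Projective manifolds without finite symmetry]{On rational projective manifolds without finite symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

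\begin{document}

\begin{abstract}
We show that a simply connected complex projective manifold need not have any topological symmetry. For every $n\geq 10$ we construct infinitely many iterated blow-ups of $(\PP^1)^n$ whose only homeomorphism of finite order is the identity. In particular, these rational varieties are not homeomorphic to the complex points of any smooth variety defined over $\R$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

A closed manifold is called \emph{asymmetric} if no nontrivial finite group acts on it effectively by homeomorphisms. Such manifolds have been known since the work of Conner, Raymond and Weinberger \cite{CRW}, whose examples are aspherical and owe their asymmetry to the fundamental group. Raymond and Schultz asked whether there is a simply connected one (see \cite{BH,PuppeSurvey}).

When the fundamental group is trivial, one tries to exclude a periodic map by means of the cohomology ring. There are two cases:
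\begin{enumerate}
\item the map induces a nontrivial automorphism of the ring, or
\item it induces the identity, in which case Smith theory compares the ring with the cohomology of the fixed point set.
\end{enumerate}
Puppe recast the second case as a problem about deformations of algebras \cite{PuppeDef}, and later proved:

\begin{theorem}\cite{Puppe6}
There are closed simply connected $6$--manifolds on which no nontrivial finite group acts effectively and preserving orientation.
\end{theorem}

The remaining orientation-reversing involutions, which resemble complex conjugation, are a serious obstacle. Kreck's argument excluding them \cite{Kreck} had to be weakened in a corrigendum, and Olbermann \cite{Olbermann} constructed such involutions on a large class of $6$--manifolds.

This paper concerns the manifolds of algebraic geometry. \emph{Must a simply connected smooth complex projective variety admit a nontrivial periodic homeomorphism?} Two difficulties are special to this setting. First, one cannot choose a convenient cohomology ring and realize it by surgery. Second, the familiar examples (toric varieties, flag varieties, complete intersections in projective space) all deform to varieties defined over $\R$, and so carry an involution. Kharlamov and Kulikov \cite{KK} found rigid surfaces with no real structure, but these are ball quotients, and so have infinite fundamental group.

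We answer the question in the negative, with varieties birational to projective space. The variety $X_{n,d}$ below is obtained from $(\PP^1)^n$ in two steps:
\begin{enumerate}
\item We blow up $A\times(\PP^1)^{n-6}$, where $A\subset(\PP^1)^6$ is the square of an elliptic curve with complex multiplication. The embedding depends on $d$.
\item For each edge $\{i,j\}$ of a certain graph on $n$ vertices, we blow up a subvariety of the form $\{x_i=a,\ x_j=b\}$.
\end{enumerate}

\begin{theoremA}
Let $n\geq 10$, and let $d\geq 3$ be odd. The smooth projective rational $n$--fold $X_{n,d}$ is asymmetric, as is every closed topological manifold homotopy equivalent to it. For fixed $n$, distinct values of $d$ give distinct homotopy types.
\end{theoremA}

Smooth projective rational varieties are simply connected. Thus the question of Raymond and Schultz has a positive answer even among projective manifolds, and hence among K\"ahler and symplectic manifolds. No smoothness or local linearity is assumed of the actions. It also follows that $X_{n,d}$ does not have the homotopy type of the complex points of any smooth proper real variety (Corollary \ref{cor:real}). We do not claim that the bound $n\geq 10$ is optimal.

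Two ideas in the proof come from earlier work. Recording an endomorphism of a complex torus in the cohomology ring of a blow-up is due to Voisin \cite{Voisin}; Charles \cite{Charles} combined it with complex multiplication to distinguish conjugate varieties. Lifting relations to equivariant cohomology, and constraining the lifts by syzygies, is Puppe's method \cite{PuppeDef,Puppe6}. Our contribution is a configuration of centers for which a few syzygies suffice, at all primes at once, together with an argument that requires no knowledge of the action in degrees above two.

The paper is arranged as follows.

Section \ref{sec:prelim} recalls what we need from equivariant cohomology and gives a criterion for an action of $\Z/p$ to be trivial.

Section \ref{sec:varieties} constructs $X_{n,d}$ and computes the relevant products in its cohomology.

Section \ref{sec:aut} determines, up to some signs, how an automorphism of the cohomology ring acts in degree two.

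Section \ref{sec:equiv} verifies the criterion of Section \ref{sec:prelim} and proves Theorem \ref{thm:main}.

Section \ref{sec:examples} describes the smallest case, and the symmetries which reappear when either step of the construction is weakened.

\section{Equivariant preliminaries}\label{sec:prelim}

Throughout, $p$ is a prime, $G=\Z/p$, and $\F$ is the field with $p$ elements. We use \v{C}ech cohomology, since fixed point sets may be wild. In this section, $M$ is a closed, simply connected, oriented topological manifold of dimension $2n$, and $G$ acts on $M$ by orientation-preserving homeomorphisms.

\begin{notation}
We write $H^*_G(M)=H^*(M\times_G EG;\F)$. The class $u\in H^2(BG;\F)$ is the reduction of a generator of $H^2(BG;\Z)$, so that $u^k$ spans $H^{2k}(BG;\F)$ for all $k\geq 0$. A \emph{lift} of a class on $M$ is a class on $M\times_G EG$ restricting to it on the fiber. Evaluation on the fundamental class is written $\int$.
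\end{notation}

\subsection{The Borel spectral sequence}
The fibration $M\times_GEG\to BG$ has a multiplicative spectral sequence
\[E_2^{a,b}=H^a(G;H^b(M;\F))\ \Longrightarrow\ H_G^{a+b}(M),\]
and similarly over $\Z$. Let $\cF^0\supseteq\cF^1\supseteq\cdots$ be the associated filtration of $H^*_G(M)$. The subspace $\cF^1$ is the kernel of restriction to the fiber.

No differential enters the column $a=1$. Hence there are inclusions
\begin{equation}\label{eq:column}
\cF^1H^{b+1}_G(M)/\cF^2H^{b+1}_G(M)\ \subseteq\ H^1(G;H^b(M;\F)).
\end{equation}
Under these inclusions, multiplication by a lift of a class $z\in H^2(M;\F)$ corresponds to the map induced by multiplication by $z$ on the coefficients.

No differential enters the top row $b=2n$ either. This gives an $H^*(BG;\F)$--linear edge map
\[\textstyle\int_G\colon H^m_G(M)\longrightarrow H^{m-2n}(BG;\F).\]
It vanishes for $m<2n$. For $m=2n$, it is restriction to the fiber followed by $\int$.

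We use the localization theorem in the following form.

\begin{theorem}[{\cite[\S4]{Quillen}, \cite[Ch.~3]{AP}}]\label{thm:loc}
If $G=\Z/p$ acts continuously on a compact Hausdorff space $K$, then restriction induces an isomorphism $u^{-1}H^*_G(K)\to u^{-1}H^*(K^G\times BG;\F)$.
\end{theorem}

\subsection{A criterion for triviality}
For the rest of this section, assume that
\begin{itemize}
\item $G$ acts trivially on $H^2(M;\F)$, and
\item there are invariant classes $f_1,\dots,f_n\in H^2(M;\Z)$ with $\int f_1\cdots f_n=1$.
\end{itemize}

\begin{lemma}\label{lem:lift}
Each $f_i$ has an integral lift, and every class in $H^2(M;\F)$ has a lift. If $z\mapsto\wt z$ is a linear choice of lifts on $H^2(M;\F)$, then every element of $\cF^2H^4_G(M)$ has the form $u\wt\lambda+cu^2$, with $\lambda\in H^2(M;\F)$ and $c\in\F$.
\end{lemma}

\begin{proof}
The row $b=1$ of the spectral sequence vanishes. So the only obstruction to lifting an invariant class of degree two is its image under $d_3$, which lies in $H^3(BG)$. Over $\Z$ this group is zero, and the $f_i$ lift.

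Let $\xi\in H^{2n}_G(M)$ be the reduction of the product of these lifts. Then $\int_G\eta\,\xi=\eta$ for every $\eta\in H^*(BG;\F)$. Hence $H^*(BG;\F)$ injects into $H^*_G(M)$, and no nonzero differential enters the bottom row. Thus the obstruction also vanishes over $\F$.

Finally, $E_2^{2,2}=u\cdot H^2(M;\F)$ is represented by the classes $u\wt\lambda$, the group $E_2^{3,1}$ is zero, and $E_2^{4,0}$ is spanned by $u^2$.
\end{proof}

\begin{lemma}\label{lem:criterion}
Suppose that each $f_i$ has an integral lift whose reduction $\varphi_i\in H^2_G(M)$ satisfies $\varphi_i^2=0$. Then $G$ acts trivially on $M$.
\end{lemma}

\begin{proof}
Let $K=M^G$. The integral cohomology of $BG$ vanishes in odd degrees, and $H^1(K;\Z)$ is torsion-free. The K\"unneth formula therefore gives
\[H^2(K\times BG;\Z)=H^2(K;\Z)\oplus\big(H^0(K;\Z)\otimes H^2(BG;\Z)\big).\]
So $\varphi_i$ restricts to $f_i|_K+w_iu$ for some locally constant function $w_i\colon K\to\F$. The coefficient of $u^2$ in the square of this class is $w_i^2$, so $w_i=0$. Consequently $\varphi_1\cdots\varphi_n$ restricts to $(f_1\cdots f_n)|_K\in H^{2n}(K;\F)$.

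If $K\neq M$, Alexander duality gives $H^{2n}(K;\F)\cong H_0(M,M\setminus K;\F)=0$. By Theorem \ref{thm:loc}, some power $u^k$ then annihilates $\varphi_1\cdots\varphi_n$. This is impossible, because $\int_Gu^k\varphi_1\cdots\varphi_n=u^k\neq0$.
\end{proof}

\section{The varieties and their cohomology rings}\label{sec:varieties}

Fix $n\geq 10$ and an odd integer $d\geq3$. Set $I=\{1,\dots,6\}$ and $J=\{7,\dots,n\}$.

\subsection{Geometric data: An abelian surface and a graph}
Let $\omega=e^{2\pi\sqrt{-1}/3}$, let $E=\C/\Z[\omega]$, and let $A=E\times E$. Define homomorphisms $q_r\colon A\to E$ by
\[q_1(x,y)=x,\qquad q_2(x,y)=y,\qquad q_3(x,y)=x-y,\qquad q_4(x,y)=x+\omega y.\]
Since $\omega$ and $1+\omega$ are units in $\Z[\omega]$, the map $(q_r,q_s)\colon A\to E\times E$ is an isomorphism whenever $r\neq s$. So the classes $\theta_r=q_r^*[\mathrm{pt}]\in H^2(A;\Z)$ satisfy $\theta_r^2=0$, and $\int_A\theta_r\theta_s=1$ for $r\neq s$.

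Choose maps $\mu,\mu'\colon E\to\PP^1$ of degree two which together embed $E$ in $\PP^1\times\PP^1$. Choose also a map $\nu\colon E\to\PP^1$ of degree $d$. Then
\[(\mu q_1,\ \mu'q_1,\ \mu q_2,\ \mu'q_2,\ \nu q_3,\ \nu q_4)\colon A\longrightarrow(\PP^1)^6\]
is an embedding, because its first four coordinates already give one. The point classes of the six factors restrict to
\begin{equation}\label{eq:restr}
2\theta_1,\quad 2\theta_1,\quad 2\theta_2,\quad 2\theta_2,\quad d\theta_3,\quad d\theta_4.
\end{equation}
Let $W$ be the blow-up of $(\PP^1)^6$ along $A$. Put $Y=W\times(\PP^1)^J$, and let $x_1,\dots,x_n\colon Y\to\PP^1$ be the coordinate maps.

\begin{definition}\label{def:graph}
The simple graph $\Gamma$ has vertex set $I\sqcup J$ and the following edges.
\begin{itemize}
\item Any two of the vertices $7,8,9,10$ are joined.
\item Each vertex of $I$ is joined to each of $7,8,9,10$, except that the four edges $\{1,7\}$, $\{2,8\}$, $\{3,7\}$, $\{5,9\}$ are omitted.
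\item Each vertex $k\geq 11$ is joined to $k-1$, $k-2$ and $k-3$.
\end{itemize}
\end{definition}

The graph $\Gamma$ is connected, every edge has an endpoint in $J$, and \emph{every vertex has at least three neighbors in $J$}.

\subsection{The blow-ups}
For each edge $c$ and each $i\in c$, choose a point $a_{i,c}\in\PP^1$. By generic smoothness, a general choice has the following two properties:
\begin{itemize}
\item for fixed $i$, the points $a_{i,c}$ are distinct;
\item for every set $S$ of vertices and every choice of edges $c(i)\ni i$, the point $(a_{i,c(i)})_{i\in S}$ is a regular value of $(x_i)_{i\in S}\colon Y\to(\PP^1)^S$.
\end{itemize}

\begin{construction}\label{con:X}
For an edge $c=\{i,j\}$, let
\[Z_c=\{x_i=a_{i,c},\ x_j=a_{j,c}\}\subset Y.\]
Define $X=X_{n,d}$ to be the fiber product over $Y$ of the blow-ups $\mathrm{Bl}_{Z_c}Y$, as $c$ runs over the edges of $\Gamma$. For $j\in J$, define $X_j$ in the same way, using $W\times(\PP^1)^{J\setminus\{j\}}$ and the graph obtained from $\Gamma$ by deleting the vertex $j$.
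\end{construction}

Edges with a common vertex have disjoint centers. Near any point of $Y$, the equations of all the centers through that point form part of a coordinate system. Hence $X$ is smooth, and is obtained by blowing up the successive preimages of the $Z_c$, in any order. In particular, $X$ is projective and rational, and therefore simply connected.

Each of these successive centers is smooth. It is the preimage of a slice $(\PP^1)^{n-2}$ under a birational morphism to $(\PP^1)^n$, and so is connected by Zariski's main theorem. That morphism is an isomorphism over the generic point of the slice. Thus each center is itself rational and simply connected.

\begin{notation}
Let $f_i\in H^2(X;\Z)$ be the pullback of the point class under $x_i$. Let $D$ be the pullback of the class of the exceptional divisor of $W$, and let $e_c$ be the class of the exceptional divisor over $Z_c$. For a set $S$ of vertices, put $f_S=\prod_{k\in S}f_k$, and write $\bar S$ for the complement of $S$. The same symbols denote the images of these classes with other coefficients, and the corresponding classes on $X_j$.
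\end{notation}

\subsection{Explicit calculations}
By the blow-up formula, the following two statements hold with any coefficients.
\begin{itemize}
\item The classes $f_i$, $e_c$ and $D$ form a basis of $H^2(X)$. We write $z[b]$ for the coefficient of a basis element $b$ in a class $z$.
\item There is an isomorphism $H^1(A)\to H^3(X)$, written $\alpha\mapsto\wh\alpha$. It pulls $\alpha$ back to the exceptional divisor of $W$, pushes it forward to $W$, and pulls the result back to $X$.
\end{itemize}

For an edge $c=\{i,j\}$, and any other edge $c'$ meeting $c$, we have
\begin{equation}\label{eq:rel}
f_i^2=0,\qquad f_ie_c=0,\qquad e_c^2+f_if_j=0,\qquad e_ce_{c'}=0.
\end{equation}
The first three relations are pulled back from the blow-up of $\PP^1\times\PP^1$ at a point. The last holds because the two divisors are disjoint.

The exceptional divisor of $W$ is a $\PP^3$--bundle over the surface $A$, and $D$ restricts to minus the hyperplane class on each fiber. So $Df_S=0$ whenever $|S\cap I|\geq3$. For the same reason, if $a,b\in I$ and $\alpha,\beta\in H^1(A)$, then
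\begin{equation}\label{eq:D}
\int_XD^4f_af_bf_J=-\int_Af_af_b,\qquad\qquad
\int_X\wh\alpha\,\wh\beta\,D^2f_af_J=-\int_A\alpha\beta f_a.
\end{equation}
Here the restrictions of the $f_a$ to $A$ are given by \eqref{eq:restr}. All of these statements also hold on $X_j$, with $J\setminus\{j\}$ in place of $J$.

\begin{lemma}\label{lem:detect}
For $z\in H^2(X)$, a vertex $i$ and an edge $c$, we have
\begin{equation}\label{eq:dual}
\int z\,f_{\overline{\{i\}}}=z[f_i],\qquad\qquad\int z\,e_cf_{\bar c}=-z[e_c].
\end{equation}
If $z\in H^2(X;\F)$ pairs to zero with every product of $n-1$ classes of degree two, then $z=0$. The same holds on $X_j$, with $n-2$ in place of $n-1$.
\end{lemma}

\begin{proof}
Both test classes in \eqref{eq:dual} contain at least five factors $f_a$ with $a\in I$, so both annihilate $D$. On the other basis elements, \eqref{eq:dual} follows from \eqref{eq:rel} and $\int f_1\cdots f_n=1$.

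A class $z$ as in the second statement is therefore a multiple of $D$. By \eqref{eq:restr} and \eqref{eq:D}, the class $D$ pairs to $-4$ with $D^3f_1f_3f_J$, and to $-d^2$ with $D^3f_5f_6f_J$. These integers are coprime, so $z=0$. The proof for $X_j$ is identical.
\end{proof}

For $j\in J$, the variety $X$ is the blow-up of $X_j\times\PP^1$ along the centers indexed by the edges at $j$. Let $\pi_j\colon X\to X_j$ be the resulting projection. Identifying $H^2(X_j)$ with its pullback, we have
\[H^2(X)=H^2(X_j)\oplus V_j,\qquad\text{where}\qquad V_j=\mathrm{Span}\langle f_j,\ e_c : c\ni j\rangle.\]
Let $\pr_j$ be the projection onto the first summand. It deletes the coefficients of the basis elements lying in $V_j$.

\begin{lemma}\label{lem:push}
Let $j\in J$, let $c=\{i,j\}$ be an edge, and let $z\in H^2(X)$ and $y\in H^2(X_j)$. Then $\pi_{j*}z=z[f_j]\in H^0(X_j)$, and
\[\pi_{j*}(yz)=z[f_j]\,y,\qquad\pi_{j*}(f_jz)=\pr_jz,\qquad\pi_{j*}(e_cz)=-z[e_c]\,f_i.\]
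\end{lemma}

\begin{proof}
On a general fiber of $\pi_j$, the class $f_j$ has degree one and every other basis element has degree zero. This gives the formula for $\pi_{j*}z$, and the projection formula gives the next one. By \eqref{eq:rel},
\[f_jz=f_j\,\pr_jz\qquad\text{and}\qquad e_cz=e_c\,\pr_jz-z[e_c]\,f_if_j.\]
The last two formulas follow by the projection formula again.
\end{proof}

\begin{lemma}\label{lem:odd}
For each $j\in J$ there are a polynomial $P_j$ in classes of degree two and a nondegenerate bilinear form $B$ on $H^3(X;\F)$ such that
\[\int z\,\xi\eta\,P_j=z[f_j]\,B(\xi,\eta)\]
for all $z\in H^2(X;\F)$ and $\xi,\eta\in H^3(X;\F)$.
\end{lemma}

\begin{proof}
Put $y=f_1+f_3$ if $p$ is odd, and $y=f_5+f_6$ if $p=2$. Let $P_j=yD^2f_{J\setminus\{j\}}$. The class $\wh\alpha\wh\beta P_j$ is pulled back from $X_j$. So Lemma \ref{lem:push} and \eqref{eq:D} give the formula, with $B(\wh\alpha,\wh\beta)=-\int_A\alpha\beta y$.

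Modulo $p$, the restriction of $y$ to $A$ is a nonzero multiple of $\theta_r+\theta_s$ for some $r\neq s$. Under the isomorphism $(q_r,q_s)\colon A\to E\times E$, the form $\int_A\alpha\beta(\theta_r+\theta_s)$ is the orthogonal sum of two copies of the intersection form of $E$. Hence $B$ is nondegenerate.
\end{proof}

\section{Automorphisms of the cohomology ring}\label{sec:aut}

The goal of this section is:

\begin{proposition}\label{prop:aut}
Every graded ring automorphism of $H^*(X;\Z)$ fixes each $f_i$, and fixes $D$ and each $e_c$ up to sign. Moreover, the graded ring $H^*(X_{n,d};\Z)$ determines $d$.
\end{proposition}

We first recover the graph $\Gamma$ from the ring. For an edge $c=\{i,j\}$, put $U_c=\mathrm{Span}_\C\langle f_i,f_j,e_c\rangle$ and
\[\cN_c=\{z\in U_c : 2z[f_i]z[f_j]=z[e_c]^2\}.\]
This is an irreducible quadric cone which spans $U_c$.

\begin{lemma}\label{lem:squarezero}
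The set $\{z\in H^2(X;\C):z^2=0\}$ is the union of the cones $\cN_c$.
\end{lemma}

\begin{proof}
The elements of $\cN_c$ have square zero by \eqref{eq:rel}. Conversely, suppose that $z^2=0$. The fiber of $X\to(\PP^1)^n$ over a general point of $A\times(\PP^1)^J$ is a copy of $\PP^3$. On it, $z$ restricts to $-z[D]$ times the hyperplane class. So $z[D]=0$.

Write $z_i=z[f_i]$ and $z_c=z[e_c]$, and set $z_{\{i,j\}}=0$ if $\{i,j\}$ is not an edge. For distinct vertices $i,j$, and for an edge $c$ and a vertex $k\notin c$, the relations \eqref{eq:rel} give
\[0=\int z^2f_{\overline{\{i,j\}}}=2z_iz_j-z_{\{i,j\}}^2,\qquad\quad
0=\int z^2e_cf_{\overline{c\cup\{k\}}}=-2z_kz_c.\]
Suppose that $z_c\neq0$ for some edge $c$. The second equation gives $z_k=0$ for all $k\notin c$. The first then gives $z_{c'}=0$ for all $c'\neq c$, and $z\in\cN_c$.

If instead every $z_c$ vanishes, the first equation shows that $z$ is a multiple of a single $f_i$. It then lies in $\cN_c$ for any edge $c\ni i$.
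\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:aut}]
Let $g\colon H^*(X_{n,d};\Z)\to H^*(X_{n,d'};\Z)$ be an isomorphism of graded rings.

\smallskip
\noindent{\bf Step 1: $g$ is a signed permutation in degree two.}
By Lemma \ref{lem:squarezero}, $g$ permutes the cones $\cN_c$, and hence their spans $U_c$. For $c\neq c'$, the intersection $U_c\cap U_{c'}$ is $\C f_i$ if the two edges share a vertex $i$, and is zero otherwise. Every vertex lies on at least two edges. So there is an automorphism $\sigma$ of $\Gamma$ with $g(f_i)=\varepsilon_if_{\sigma(i)}$, where $\varepsilon_i=\pm1$.

For $c=\{i,j\}$, the class $e_c$ spans the common annihilator of $f_i$ and $f_j$ in $U_c$. Hence $g(e_c)=\pm e_{\sigma(c)}$. The relation $e_c^2=-f_if_j$ then gives $\varepsilon_i=\varepsilon_j$. Since $\Gamma$ is connected, the $\varepsilon_i$ have a common value $\varepsilon$.

It follows that $g$ permutes the test classes in \eqref{eq:dual}, up to sign. Their common annihilator in $H^2$ is $\Z D$, so $g(D)=\pm D$.

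\smallskip
\noindent{\bf Step 2: $d=d'$ and $\sigma$ is the identity.}
For a set $S$ of $n-4$ vertices, put $m(S)=|\int D^4f_S|$. By Step 1, the value of $m(S)$ on $X_{n,d}$ equals the value of $m(\sigma(S))$ on $X_{n,d'}$. Now $m(S)$ vanishes unless $S=J\cup\{a,b\}$ with $a,b\in I$. In that case, by \eqref{eq:restr} and \eqref{eq:D}, it equals
\begin{itemize}
\item $0$ if $\{a,b\}$ is $\{1,2\}$ or $\{3,4\}$,
\item $d^2$ if $\{a,b\}=\{5,6\}$, and
\item $4$ or $2d$ otherwise.
\end{itemize}
The only odd value is $d^2$, so $d=d'$. From now on we take $g$ to be an automorphism of $H^*(X;\Z)$.

The set $J$ is the intersection of the sets $S$ with $m(S)\neq0$. So $\sigma$ preserves $J$ and $I$. It also preserves $\{5,6\}$, and permutes the two pairs $\{1,2\}$ and $\{3,4\}$. Finally, it preserves $\{7,8,9,10\}$, which is the set of neighbors of $I$.

The vertices of $I$ of valence four are $4$ and $6$. They are therefore fixed, and hence so are $3$ and $5$. The omitted edges $\{3,7\}$ and $\{5,9\}$ show that $7$ and $9$ are fixed. Of the vertices $1$ and $2$, only $2$ is joined to $7$, so both are fixed. The omitted edge $\{2,8\}$ shows that $8$ is fixed, and hence so is $10$. For $k\geq11$, the vertex $k$ is the only neighbor of $k-3$ among $k,k+1,\dots,n$. By induction, $\sigma$ is the identity.

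\smallskip
\noindent{\bf Step 3: $\varepsilon=1$.}
Identify $H^3(X;\R)$ with $H^1(A;\R)$, and consider the alternating forms
\[b_r(\alpha,\beta)=\int_A\alpha\beta\theta_r,\qquad r=1,\dots,4.\]
The automorphism $g$ multiplies $H^{2n}(X)$ by $\varepsilon^n$, and multiplies each class $D^2f_af_J$ by $\varepsilon^{n-5}$. So \eqref{eq:restr} and \eqref{eq:D} give
\[b_r(g\alpha,g\beta)=\varepsilon\,b_r(\alpha,\beta).\]
In particular, $g$ preserves the radical of $b_r$. This radical is $q_r^*H$, where $H=H^1(E;\R)$.

Use $q_1^*$ and $q_2^*$ to write $H^1(A;\R)=H\oplus H$. The four radicals are then
\[H\oplus0,\qquad0\oplus H,\qquad\{(\alpha,-\alpha)\},\qquad\{(\alpha,\omega^*\alpha)\}.\]
The first three force $g=\gamma\oplus\gamma$ for some $\gamma\in GL(H)$. The fourth forces $\gamma$ to commute with $\omega^*$. The operator $\omega^*$ makes $H$ a one-dimensional complex vector space, so $\gamma$ is complex linear and $\det_\R\gamma>0$. On the other hand, $b_2$ restricts to an area form on $H\oplus0$, so $\det_\R\gamma=\varepsilon$. Hence $\varepsilon=1$.
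\end{proof}

\section{From ordinary relations to equivariant relations}\label{sec:equiv}

We can now turn to the main result.

\begin{theorem}\label{thm:main}
Let $n\geq 10$, and let $d\geq 3$ be odd. The smooth projective rational $n$--fold $X_{n,d}$ is asymmetric, as is every closed topological manifold homotopy equivalent to it. For fixed $n$, distinct values of $d$ give distinct homotopy types.
\end{theorem}

Let $M$ be a closed topological manifold homotopy equivalent to $X$, and identify their cohomology rings. Let $G=\Z/p$ act continuously on $M$. We will show that the action is trivial.

By Proposition \ref{prop:aut}, $G$ fixes each $f_i$, and so preserves the orientation. It acts on the other basis elements of $H^2(M;\Z)$ by signs. These signs are trivial if $p$ is odd, and they disappear modulo $p$ if $p=2$. Thus the hypotheses of Section \ref{sec:prelim} hold. Using Lemma \ref{lem:lift}, fix a linear choice of lifts $z\mapsto\wt z$ on $H^2(M;\F)$ such that each $\wt f_i$ is the reduction of an integral lift of $f_i$. From now on, cohomology has coefficients in $\F$.

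\begin{definition}
For a polynomial $P\in\mathrm{Sym}^*H^2(M)$, let $\wt P\in H_G^*(M)$ be the result of substituting $\wt z$ for each $z$. A \emph{relation} is an element $Q\in\mathrm{Sym}^2H^2(M)$ which maps to zero in $H^4(M)$. A \emph{syzygy} is a polynomial identity $\sum_kz_kQ_k=0$, where the $z_k$ lie in $H^2(M)$ and the $Q_k$ are relations.
\end{definition}

If $Q$ is a relation, then $\wt Q\in\cF^1H^4_G(M)$. Let $o(Q)\in H^1(G;H^3(M))$ be its image under \eqref{eq:column}. When $o(Q)=0$, Lemma \ref{lem:lift} allows us to choose $\lambda(Q)\in H^2(M)$ and $c(Q)\in\F$ with
\begin{equation}\label{eq:lambda}
\wt Q=u\,\wt{\lambda(Q)}+c(Q)\,u^2.
\end{equation}
Syzygies constrain both $o(Q)$ and $\lambda(Q)$.

\begin{lemma}\label{lem:syzygy}
Let $\sum_kz_kQ_k=0$ be a syzygy, and let $j\in J$.
\begin{enumerate}
\item We have $\sum_kz_k[f_j]\,o(Q_k)=0$.
\item If $o(Q_k)=0$ for all $k$, then $\sum_k\pi_{j*}\big(z_k\lambda(Q_k)\big)=0$ in $H^2(X_j)$.
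\end{enumerate}
\end{lemma}

\begin{proof}
Substituting lifts in the syzygy gives $\sum_k\wt z_k\wt Q_k=0$ in $H^6_G(M)$.

(1) By \eqref{eq:column}, we have $\sum_kz_k\cdot o(Q_k)=0$ in $H^1(G;H^5(M))$. With $P_j$ and $B$ as in Lemma \ref{lem:odd}, define
\[T\colon H^5(M)\to\mathrm{Hom}(H^3(M),\F),\qquad T(\zeta)(\eta)=\int\zeta\eta P_j.\]
This map is $G$--equivariant, because $P_j$ and the orientation are invariant. Hence so is the map $B^\flat\colon\xi\mapsto T(f_j\xi)=B(\xi,\cdot\,)$, which is an isomorphism. By Lemma \ref{lem:odd}, the composite of $T$ with multiplication by $z$ is $z[f_j]B^\flat$. Applying $(B^\flat)^{-1}T$ to the coefficients proves (1).

(2) By \eqref{eq:lambda},
\[u\sum_k\wt z_k\wt{\lambda(Q_k)}+u^2\sum_kc(Q_k)\wt z_k=0.\]
Let $P$ be a product of $n-2$ classes in $H^2(X_j)$. Multiply this identity by $\wt P$ and apply $\int_G$. The second sum contributes nothing, since $\wt z_k\wt P$ has degree $2n-2$. We obtain $\int P\sum_kz_k\lambda(Q_k)=0$. By the projection formula, the class $\sum_k\pi_{j*}(z_k\lambda(Q_k))$ pairs to zero with every such $P$. It vanishes by Lemma \ref{lem:detect}.
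\end{proof}

The maps $\pi_{j*}$ enter here only as linear maps on cohomology. They need not be related to the action in any way.

\begin{proposition}\label{prop:square}
For each vertex $i$ there is $\beta\in\F$ such that $(\wt f_i-\beta u)^2=0$ in $H^4_G(M)$.
\end{proposition}

\begin{proof}
Choose three distinct neighbors $j_1,j_2,j_3\in J$ of $i$, and abbreviate
\[f=f_i,\qquad h_s=f_{j_s},\qquad e_s=e_{\{i,j_s\}},\qquad R_s=e_s^2+fh_s.\]
In what follows, $s$ and $t$ are distinct elements of $\{1,2,3\}$. By \eqref{eq:rel}, the quadrics $f^2$, $h_s^2$, $fe_s$, $h_se_s$, $e_se_t$ and $R_s$ are relations. They satisfy the following syzygies:
\begin{align}
h_s\cdot(h_se_s)&=e_s\cdot(h_s^2),\label{eq:s1}\\
h_s\cdot(e_se_t)&=e_t\cdot(h_se_s),\label{eq:s2}\\
h_s\cdot R_s&=e_s\cdot(h_se_s)+f\cdot(h_s^2),\label{eq:s3}\\
h_s\cdot(fe_s)&=f\cdot(h_se_s),\label{eq:s4}\\
h_s\cdot(f^2)&=f\cdot R_s-e_s\cdot(fe_s),\label{eq:s5}\\
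h_s\cdot(fe_t)&=e_t\cdot R_s-e_s\cdot(e_se_t).\label{eq:s6}
\end{align}

\smallskip
\noindent{\bf Step 1: The classes $o(Q)$.}
In each syzygy, the multipliers on the right are among $f$, $e_s$ and $e_t$, whose $h_s$--coefficients are zero. Lemma \ref{lem:syzygy}(1), with $j=j_s$, shows that $o(Q)=0$ for each relation $Q$ appearing on the left. So $\lambda(Q)$ is defined for
\[Q=h_se_s,\quad e_se_t,\quad R_s,\quad fe_s,\quad f^2.\]
These include all the relations occurring in \eqref{eq:s4}, \eqref{eq:s5} and \eqref{eq:s6}.

\smallskip
\noindent{\bf Step 2: The linear terms.}
Put $\beta_s=\lambda(fe_s)[e_s]$ and $\gamma_s=\lambda(R_s)[h_s]$. Apply Lemma \ref{lem:syzygy}(2), with $j=j_s$, to \eqref{eq:s4}, \eqref{eq:s5} and \eqref{eq:s6}. The classes $f$ and $e_t$ lie in $H^2(X_{j_s})$, so Lemma \ref{lem:push} gives
\begin{align}
\pr_{j_s}\lambda(fe_s)&=\lambda(h_se_s)[h_s]\;f,\label{eq:p1}\\
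\pr_{j_s}\lambda(f^2)&=(\gamma_s+\beta_s)\,f,\label{eq:p2}\\
\pr_{j_s}\lambda(fe_t)&=\gamma_s\,e_t+\lambda(e_se_t)[e_s]\;f.\label{eq:p3}
\end{align}
A basis element of $H^2(M)$ lies in at most two of $V_{j_1}$, $V_{j_2}$, $V_{j_3}$. So each coefficient of a class can be read from one of its three projections $\pr_{j_s}$.

It follows from \eqref{eq:p2} that $\lambda(f^2)=(\gamma_1+\beta_1)f$. It follows from \eqref{eq:p1} and \eqref{eq:p3} that each $\lambda(fe_t)$ is a combination of $f$ and $e_t$. Comparing coefficients of $e_t$ in \eqref{eq:p3} gives $\beta_t=\gamma_s$ whenever $s\neq t$. Since there are three indices,
\[\beta_1=\gamma_2=\beta_3=\gamma_1.\]
Call this common value $\beta$. Then
\[\lambda(f^2)=2\beta f\qquad\text{and}\qquad\lambda(fe_1)=\alpha f+\beta e_1\]
for some $\alpha\in\F$.

\smallskip
\noindent{\bf Step 3: The constant term.}
Put $\varphi=\wt f-\beta u$ and $\psi=\wt e_1-\alpha u$. By Step 2 and \eqref{eq:lambda}, there are $\kappa,\kappa'\in\F$ with
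\[\varphi^2=\kappa u^2\qquad\text{and}\qquad\varphi\psi=\kappa'u^2.\]
Computing $\varphi^2\psi$ in two ways gives $\kappa u^2\psi=\kappa'u^2\varphi$. Let $c=\{i,j_1\}$. Multiply this equation by a lift of $e_cf_{\bar c}$ and apply $\int_G$. By \eqref{eq:dual}, the left side becomes $-\kappa u^2$ and the right side becomes zero. So $\kappa=0$, and $\varphi^2=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The class $u$ is the reduction of an integral class on $BG$. So each class $\wt f_i-\beta u$ supplied by Proposition \ref{prop:square} is again the reduction of an integral lift of $f_i$. By Lemma \ref{lem:criterion}, $G$ acts trivially on $M$. The prime $p$ was arbitrary, and every nontrivial finite group has a subgroup of prime order. Hence $M$ is asymmetric. The last assertion follows from Proposition \ref{prop:aut}.
\end{proof}

\begin{corollary}\label{cor:real}
The manifold $X_{n,d}$ is not homotopy equivalent to $V(\C)$ for any smooth proper variety $V$ over $\R$. Every Riemannian metric on $X_{n,d}$ has trivial isometry group.
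\end{corollary}

\begin{proof}
Such a variety $V$ would have positive dimension, so complex conjugation would be a nontrivial involution of the closed manifold $V(\C)$. This contradicts Theorem \ref{thm:main}. The isometry group of a closed Riemannian manifold is a compact Lie group, and every nontrivial compact Lie group contains an element of prime order.
\end{proof}

\section{Examples}\label{sec:examples}

The smallest case of the construction is $X_{10,3}$. Here $\Gamma$ has $26$ edges. So $X_{10,3}$ is obtained from $(\PP^1)^{10}$ by $27$ blow-ups along smooth connected centers, and it has $b_2=37$ and $b_3=4$.

Two variants show what each part of the construction does. First, omit the blow-up along $A$, and take all the points $a_{i,c}$ to be real. The resulting variety is defined over $\R$, and complex conjugation acts on it with $f_i\mapsto-f_i$. This is the possibility $\varepsilon=-1$ in Section \ref{sec:aut}. Odd cohomology is needed to exclude it at the level of rings, since a ring concentrated in even degrees always has the automorphism acting by $(-1)^k$ in degree $2k$.

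Second, keep $A$, but replace $\Gamma$ by a graph in which some vertex $j\in J$ has only two neighbors. Choose the coordinate $x_j$ so that the two points $a_{j,c}$ are $0$ and $\infty$. Rotation of this coordinate preserves every center, so the circle acts effectively on the blow-up. With only two indices, Step 2 in the proof of Proposition \ref{prop:square} no longer forces $\beta_1=\beta_2$. The difference $\beta_1-\beta_2$ is, up to sign, the weight of the rotation, and it is the third neighbor that forces this weight to vanish.

\end{document}
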